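# Alexandrov's theorem for the fractional perimeter without regularity assumptions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that balls are the only volume-constrained critical points of the fractional perimeter among sets of finite positive measure and locally finite fractional perimeter. No regularity, boundedness or stability is assumed. We also show that the distance of a smooth set from a ball is controlled linearly by the $L^1$ oscillation of its nonlocal mean curvature. The main new tool is a maximum principle: distributional solutions of the prescribed nonlocal mean curvature equation are viscosity solutions.

## 1. Introduction

Fix $N\ge2$ and $s\in(0,1)$, and let $K(z)=|z|^{-N-s}$. The fractional perimeter and the nonlocal mean curvature of $E\subset\mathbb R^N$ are
$$P_s(E)=\int_E\int_{E^c}K(x-y)\,dy\,dx,\qquad H_E(x)=\mathrm{PV}\!\int(1-2\chi_E(y))K(x-y)\,dy .$$
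A measurable set has *locally finite $s$-perimeter* if $P_s(E\cap B_R)<\infty$ for all $R$. Its first variation along the flow of $X\in C_c^\infty(\mathbb R^N;\mathbb R^N)$ is then the absolutely convergent integral
$$\delta P_s(E)[X]=\int_E\int_{E^c}\Big\{\big(\operatorname{div}X(x)+\operatorname{div}X(y)\big)K(x-y)+\big(X(x)-X(y)\big)\cdot\nabla K(x-y)\Big\}\,dy\,dx .$$
For $\Omega$ open and $f\in C^\infty(\Omega)$, we say that such a set *solves $H=f$ in $\Omega$* if
$$\delta P_s(E)[X]=\int_E\operatorname{div}(fX)\qquad\text{for all }X\in C_c^\infty(\Omega;\mathbb R^N).$$
We call $E$ *critical* if it solves $H=\lambda$ in $\mathbb R^N$ for some constant $\lambda$. If $\partial E$ is $C^{1,\beta}$ with $\beta>s$, this means that $H_E=\lambda$ on $\partial E$.

### Previous results

Cabré, Fall, Solà-Morales and Weth [CFSW] proved that a bounded open set with $C^{2,\beta}$ boundary, $\beta>s$, and constant $H_E$ is a ball. Independently, Ciraolo, Figalli, Maggi and Novaga [CFMN] proved this for bounded open sets of class $C^{1,s}$. For $C^{2,\beta}$ sets they also bounded the uniform distance from a ball linearly by the Lipschitz constant of $H_E$. Estimates by the $L^2$ oscillation of $H_E$ are known for sets assumed to be nearly spherical [CeN, DKK].

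Other singular kernels are treated in [CG], again for regular sets. Bucur and Fragalà [BF1, BF2] prove rigidity for measurable sets, but for locally integrable kernels, which excludes $K$.

For the classical perimeter, Delgadino and Maggi [DM] removed all regularity assumptions: critical sets of finite volume and perimeter are finite unions of equal balls. To my knowledge, the fractional counterpart was not known. Distributional solutions were studied by Millot, Sire and Wang [MSW]. For $H=0$, Wang and Wang [WW] recently proved smoothness near points that have a tangent half-space.

### New results

**Theorem 1.** *Let $E\subset\mathbb R^N$ have locally finite $s$-perimeter and $0<|E|<\infty$. If $E$ is critical, then $E$ is a ball, up to a null set.*

Finite volume cannot be dropped, as slabs and the periodic examples of [CFSW] show.

**Theorem 2.** *Let $E$ be a nonempty bounded open set with $C^{1,\beta}$ boundary, $\beta>s$. Let $B_E$ be the ball with the same volume and barycenter. Then*
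$$|E\triangle B_E|\le C(N)\,\frac{(\operatorname{diam}E)^{N+s+2}}{|E|^{1+1/N}}\ \inf_{\lambda\in\mathbb R}\int_{\partial E}|H_E-\lambda|\,d\mathcal H^{N-1}.$$

No derivative of $H_E$ appears, and no closeness to a ball is assumed. Ellipsoids show that the linear rate is optimal. Two distant balls show that some dependence on the diameter is necessary. The uniform distance used in [CFMN] cannot be controlled by this deficit, since the deficit of $B_1\setminus\overline{B_r}$ is $O(r^{N-1-s})$.

Suppose that a ball $B$ of radius $d$ satisfies $|E\cap B|=0$ and $x_0\in\partial B$. Then the principal value $H_E(x_0)$ exists in $(-\infty,+\infty]$. With $h_0$ the curvature of the unit ball,
$$H_E(x_0)=-h_0d^{-s}+2\int_{(E\cup B)^c}K(x_0-y)\,dy.\tag{1.1}$$

**Theorem 3.** *Let $E$ solve $H=f$ near $x_0$, with $|E\cap B_r(x_0)|>0$ for all $r>0$. If there is a ball $B$ with $|E\cap B|=0$ and $x_0\in\partial B$, then $H_E(x_0)\le f(x_0)$.*

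### Method

We do not use moving planes. Section 3 proves Theorem 2 by comparing the curvatures at the two ends of each chord. This is an infinitesimal form of continuous Steiner symmetrization [Br], in the spirit of [CHVY, GPSY]. It applies to a singular critical set once its regularized curvatures are known to converge in $L^1(\partial E)$.

Section 4 proves Theorem 3 by an inversion and a positivity identity for three coupled Gaussian points. Sections 5 and 6 deduce the $L^1$ convergence. Apart from textbook facts, we use two results without proof: the extension theorem of [CS], and the flatness theorem for viscosity solutions [CRS, Mo]. Both are stated where they are used.

## 2. Preliminaries

Let $G_\ell(z)=(2\pi\ell^2)^{-N/2}e^{-|z|^2/2\ell^2}$. For a suitable $c_0>0$,
$$K=\int_0^\infty G_\ell\,d\mu(\ell),\qquad d\mu(\ell)=c_0\ell^{-1-s}\,d\ell .$$
Put
$$K^\varepsilon=\int_\varepsilon^\infty G_\ell\,d\mu(\ell),\qquad H_E^\varepsilon=K^\varepsilon*(1-2\chi_E)\in C^\infty(\mathbb R^N).$$
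Then $\nabla K^\varepsilon(z)=-\kappa_\varepsilon(|z|)z$, where $\kappa_\varepsilon$ is positive and decreasing. As $\varepsilon\downarrow0$, we have $K^\varepsilon\uparrow K$ and $\kappa_\varepsilon(r)\uparrow(N+s)r^{-N-s-2}$.

If $K$ is replaced by $K^\varepsilon$ in the formula for $\delta P_s$, the result is $\int_E\operatorname{div}(H^\varepsilon_EX)$. By dominated convergence,
$$\delta P_s(E)[X]=\lim_{\varepsilon\to0}\int_E\operatorname{div}(H_E^\varepsilon X).\tag{2.1}$$

Let $E$ solve $H=f$ in $\Omega$. Then $E^c$ solves $H=-f$. If $E'$ has locally finite $s$-perimeter and agrees with $E$ in $\Omega$, then (2.1) shows that
$$E'\ \text{ solves }\ H=f+2K*(\chi_E-\chi_{E'})\ \text{ in }\Omega .\tag{2.2}$$

## 3. Chords and the proof of Theorem 2

**Proposition 4.** *Let $E$ be a nonempty bounded open set of diameter $D$ with $\mathcal H^{N-1}(\partial E)<\infty$. For every $\lambda\in\mathbb R$,*
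$$|E\triangle B_E|\le C(N)\frac{D^{N+s+2}}{|E|^{1+1/N}}\ \liminf_{\varepsilon\to0}\int_{\partial E}|H_E^\varepsilon-\lambda|\,d\mathcal H^{N-1}.$$

If $\partial E$ is $C^{1,\beta}$ with $\beta>s$, comparison with tangent half-spaces shows that $H_E^\varepsilon\to H_E$ uniformly on $\partial E$. So Proposition 4 implies Theorem 2.

*Proof.* By scaling and translation, assume $B_E=B_1$. For a unit vector $e$, a *chord* is a component of the intersection of $E$ with a line parallel to $e$. We identify a chord with an interval through the coordinate $x\cdot e$. Let $m_e(x)$ be the midpoint of the chord containing $x$. This function is Borel in $(x,e)$, because the endpoints are semicontinuous. Also $\int_Em_e=\int_Ex\cdot e\,dx=0$.

**Step 1: the deficit controls the midpoints.** Write $m=m_e$, and set
$$T=\int_E\operatorname{sgn}(m)\,\partial_eH_E^\varepsilon\,dx.$$
Integrate along each chord. A boundary point is an endpoint of at most two chords. Moreover, orthogonal projection does not increase $\mathcal H^{N-1}$, even when the image is counted with multiplicity. Hence
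$$T\le2\int_{\partial E}|H_E^\varepsilon-\lambda|\,d\mathcal H^{N-1}.\tag{3.1}$$
On the other hand, symmetrizing in $x$ and $y$ gives
$$T=\iint_{E\times E}\big(\operatorname{sgn}m(x)-\operatorname{sgn}m(y)\big)\,\kappa_\varepsilon(|x-y|)\,(x-y)\cdot e\,dx\,dy .$$

Consider chords $I,J$ with midpoints $m_I>m_J$, on lines at distance $d$. The function $p=\chi_I*\chi_{-J}$ is symmetric about $m_I-m_J$ and nonincreasing away from that point. Thus $p(t)\ge p(-t)$ for $t>0$. Also $d^2+t^2\le D^2$ wherever $p(t)>0$. Therefore
$$\int_I\int_J\kappa_\varepsilon(|x-y|)(x-y)\cdot e=\int_0^\infty\kappa_\varepsilon\big(\sqrt{d^2+t^2}\big)\,t\,\big(p(t)-p(-t)\big)\,dt\ge\kappa_\varepsilon(D)(m_I-m_J)|I||J|.$$
Summing over chords and integrating over pairs of lines,
$$T\ge\kappa_\varepsilon(D)\iint_{E\times E}\big(\operatorname{sgn}m(x)-\operatorname{sgn}m(y)\big)\big(m(x)-m(y)\big)=2\kappa_\varepsilon(D)|E|\int_E|m|.\tag{3.2}$$
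By (3.1) and (3.2), it remains to prove
$$|E\triangle B_1|\le C(N)\,\mathcal A,\qquad\text{where }\ \mathcal A=\int_{S^{N-1}}\int_E|m_e|\,dx\,de .$$
We may assume that $\mathcal A$ is small.

**Step 2: the midpoints control the shape.** Call $e$ *bad* for $x\in E$ if the line $x+\mathbb Re$ contains a point $y\notin E$ with $|y|\le|x|$. Put
$$b(x)=\int_{\{e\text{ bad for }x\}}|x\cdot e|\,de.$$
On a chord $I$, the direction $e$ is bad exactly at the points of $I\setminus(-I)$. Since $\int_{I\setminus(-I)}|t|\,dt=|I||m_I|$, we get
$$\int_Eb=\mathcal A.$$

Polar coordinates centered at $x$ give
$$|B_{|x|}\setminus E|\le\frac1N\int_{\{e\text{ bad}\}}(2|x\cdot e|)^N\,de\le C|x|^{N-1}b(x).\tag{3.3}$$
Thus $b\ge c$ on $E\setminus B_2$, and $|E\setminus B_2|\le C\mathcal A$. As $\mathcal A$ is small, $|E\cap(B_2\setminus B_{1/2})|\ge|B_1|/2$. Integrating (3.3) over this set gives $|B_{1/2}\setminus E|\le C\mathcal A$.

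Now let $x\in E$ and $1/2\le\rho\le|x|\le2$. On $\partial B_\rho$, the map $y\mapsto e=(y-x)/|y-x|$ is at most two-to-one, with Jacobian $|y\cdot e|/(\rho|x-y|^{N-1})$. Moreover $|x\cdot e|\ge|y\cdot e|=|\rho^2-x\cdot y|/|x-y|$. Hence
$$b(x)\ge c\int_{\partial B_\rho\setminus E}(\rho^2-x\cdot y)^2\,d\mathcal H^{N-1}(y).\tag{3.4}$$
Thin spherical zones have uniformly small measure. So the integral of $(\rho^2-x\cdot y)^2$ over any set occupying at least half of $\partial B_\rho$ is at least $c(N)>0$.

Let $R$ be the infimum of the radii $\rho\in[1/2,2]$ for which $E$ occupies at most half of $\partial B_\rho$. Put $R=2$ if there are none. By (3.4), $b(x)\ge c$ when $R<|x|\le2$. Therefore $|E\setminus B_R|\le C\mathcal A$.

For $1/2\le\rho<R$, integrate (3.4) over $x\in E\cap\partial B_\rho$, which is more than half of the sphere. Exchanging the two integrals gives
$$\int_{E\cap\partial B_\rho}b\,d\mathcal H^{N-1}\ge c\,\mathcal H^{N-1}(\partial B_\rho\setminus E).$$
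Therefore $|B_R\setminus E|\le C\mathcal A$. Since $|E|=|B_1|$, we conclude that $|E\triangle B_1|\le2|E\triangle B_R|\le C\mathcal A$. ∎

## 4. Proof of Theorem 3

**Step 1: inversion.** Discard the null set $E\cap B$, and shrink $B$ so that $\overline B\cap\overline E=\{x_0\}$. After a similarity, $x_0=e_N$ and $B=B_{1/2}(e_N/2)$. By (2.2) we may replace $E$ by $E\cap B_{1/2}(e_N)$, since this does not change $H_E(e_N)-f(e_N)$.

Let $\iota(x)=x/|x|^2$, $F=\iota(E)$ and $u=\chi_F$. Then $\overline F$ is compact, avoids the origin, and satisfies
$$\overline F\subset\{x_N<1\}\cup\{e_N\}.$$
Put $w(x)=|x|^{s-N}$. Choose a smooth positive function $\omega$ that equals $w$ near $\overline F$ and is constant outside a compact set. Since $|\iota x-\iota y|=|x-y|/(|x||y|)$,
$$P_s(E)=\int_F\int_{F^c}w(x)w(y)K(x-y)=\mathcal P(F)+\int_Fg,$$
where
$$\mathcal P(F)=\int_F\int_{F^c}\omega(x)\omega(y)K(x-y),\qquad g=\omega\,K*(w-\omega).$$
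The function $g$ is smooth near $\overline F$. In particular $P_s(F)<\infty$. The same identity holds for small deformations of $F$. Conjugating flows by $\iota$, we obtain
$$\delta\mathcal P(F)[X]=\int_F\operatorname{div}(hX),\qquad h=|x|^{-2N}f\circ\iota-g,\tag{4.1}$$
for all smooth $X$ supported in a fixed neighborhood of $e_N$.

Set $h_\ell=\omega\,G_\ell*(\omega(1-2u))$ and $h^\rho=\int_\rho^\infty h_\ell\,d\mu$. We claim that
$$\lim_{\rho\to0}h^\rho(e_N)+g(e_N)=H_E(e_N).$$
Indeed, let $\Pi=\{x_N<1\}$. By symmetry,
$$h^\rho(e_N)=\int K^\rho(e_N-y)\big[(\omega-1)(1-2\chi_\Pi)+2\omega\chi_{\Pi\setminus F}\big](y)\,dy .$$
Apply dominated convergence to the first term and monotone convergence to the second. After adding $g(e_N)$, the limit is $\mathrm{PV}\!\int w(y)(1-2u(y))K(e_N-y)\,dy$. The substitution $y\mapsto\iota y$ turns this into $H_E(e_N)$. The two principal values agree because $B_\varepsilon(e_N)\triangle\iota(B_\varepsilon(e_N))$ contributes $O(\varepsilon^{1-s})$.

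It therefore suffices to prove
$$h^\rho(e_N)\le h(e_N)+C\rho^{1-s}\qquad(0<\rho\le1).\tag{4.2}$$

**Step 2: the test field.** As in (2.1), every $X\in C_c^\infty$ satisfies
$$\delta\mathcal P(F)[X]=\int_0^\infty\Big(\int_F\operatorname{div}(h_\ell X)\Big)d\mu(\ell).$$
The $\mu$-integral converges absolutely and is bounded by $C\|X\|_{C^1}P_s(F)$. It depends only on the values of $X$ near $\overline F$. So for large $k$ we may take $X=\eta e_N$ with $\eta=e^{k(x_N-1)}$. Put
$$V=\int_F\eta,\qquad p_\ell=\int_F\eta\;G_\ell*(1-u)\le V,\qquad T_\ell=\int_F\partial_N(\eta h_\ell).$$
In the rest of this section, constants are independent of $k$, $\ell$ and $\rho$.

The set $F$ has positive measure in every neighborhood of $e_N$. Hence $e^{ck}V\to\infty$ for every $c>0$, and the probability measures $V^{-1}\eta u\,dx$ converge to the Dirac mass at $e_N$.

Fix a cutoff $\zeta$ equal to $1$ near $e_N$, and apply (4.1) to $\zeta X$. Near $\overline F$, the remainder $(1-\zeta)X$ agrees with a field whose $C^1$ norm is $O(ke^{-ck})=o(kV)$. Thus $\delta\mathcal P(F)[X]=kV(h(e_N)+o(1))$. Subtracting the scales $\ell>\rho$, we find for each fixed $\rho$ that
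$$\int_0^\rho T_\ell\,d\mu=kV\big(h(e_N)-h^\rho(e_N)+o(1)\big)\qquad(k\to\infty).\tag{4.3}$$

Let $v=\omega u$. Differentiating $\eta h_\ell$ gives
$$T_\ell=k\int\eta v\,G_\ell*(\omega-2v)-2\int\eta v\,\partial_NG_\ell*v+\int_F\eta\,\big[\partial_N\omega\;G_\ell*(\omega-2v)+\omega\,G_\ell*\partial_N\omega\big].$$
We have $G_\ell*\omega=\omega+O(\ell)$, and similarly for $\partial_N\omega$. Since $\omega-2v=2\omega(1-u)-\omega$, the last integral is $O(p_\ell+\ell V)$. Using $v\omega=v^2$ and symmetrizing, we obtain
$$T_\ell=kQ_\ell+O(p_\ell+k\ell V),\tag{4.4}$$
where, with $t=x_N-y_N$,
$$Q_\ell=\int\eta v^2-\iint v(x)v(y)\Big[\eta(x)+\eta(y)-\frac{t\,(\eta(x)-\eta(y))}{k\ell^2}\Big]G_\ell(x-y)\,dx\,dy .$$

**Step 3: a three-point identity.** Let $\mathsf g$ be the standard Gaussian density on $\mathbb R$. Define random vectors $a=(a',a_N)$ and $b=(b',b_N)$ as follows.

- The vectors $a',b'\in\mathbb R^{N-1}$ are jointly Gaussian, each standard, with cross-covariance $\frac12\mathrm{Id}$. Thus $a'-b'$ is also standard.
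- The pair $(a_N,b_N)$ is independent of $(a',b')$ and has density $|\alpha-\beta|\,\mathsf g(\alpha-\beta)\,\chi_{\{\alpha\beta<0\}}$.

Since $\int_{|\alpha|}^\infty\tau\mathsf g(\tau)\,d\tau=\mathsf g(\alpha)$, this is a probability density with standard Gaussian marginals. So $a$ and $b$ are each standard Gaussian vectors.

Put $x=z+\ell a$ and $y=z+\ell b$. For given $x_N$ and $y_N$, the variable $z_N$ ranges over the interval between them. The integral of $\eta$ over that interval is $|\eta(x)-\eta(y)|/k$. Therefore
$$\mathbb E\int\eta(z)\,v(z+\ell a)\,v(z+\ell b)\,dz=\iint v(x)v(y)\,\frac{t\,(\eta(x)-\eta(y))}{k\ell^2}\,G_\ell(x-y)\,dx\,dy .$$
It follows that
$$Q_\ell=\mathbb E\int\eta(z)\,\big(v(z)-v(z+\ell a)\big)\big(v(z)-v(z+\ell b)\big)\,dz .$$

If $z\notin F$, then $v(z)=0$ and the product is nonnegative. If $z\in F$, then $v(z)=\omega(z)$. Since $0\le v\le\omega$, the two factors are then bounded, and are at least $-C\ell|a|$ and $-C\ell|b|$ respectively. Their product is at least $-C\ell(|a|+|b|)$. Hence $Q_\ell\ge-C\ell V$, and (4.4) gives
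$$T_\ell\ge-C(p_\ell+k\ell V).\tag{4.5}$$

**Step 4: the terms $p_\ell$ are negligible.** Let $\ell\le1/k$ and $\psi=v\sqrt\eta$, so that $\|\psi\|_2^2\le CV$. The bracket in the definition of $Q_\ell$ equals $\sqrt{\eta(x)\eta(y)}$ times
$$2\cosh\frac{kt}2-\frac{2t}{k\ell^2}\sinh\frac{kt}2 .$$
This differs from $2-t^2/\ell^2$ by $O(k^2\ell^2)$ in $L^1(G_\ell\,dz)$. Convolution with $(2-z_N^2/\ell^2)G_\ell$ has Fourier multiplier
$$(1+\ell^2\xi_N^2)e^{-\ell^2|\xi|^2/2}\le(1+\ell^2|\xi|^2)e^{-\ell^2|\xi|^2/2}.$$
By Young's inequality and Plancherel's theorem,
$$Q_\ell\ge q(\ell)-\ell q'(\ell)-Ck^2\ell^2V,\qquad\text{where }\ q(\ell)=\int\psi\,(\psi-G_\ell*\psi).$$
Since $q(\ell)=\frac12\iint(\psi(x)-\psi(y))^2G_\ell(x-y)$, we have $c\,p_\ell\le q(\ell)\le CV$. Integration by parts gives
$$\int_0^{1/k}(q-\ell q')\,\ell^{-1-s}\,d\ell\ge(1-s)\int_0^{1/k}q\,\ell^{-1-s}\,d\ell-k^sq(1/k).$$
The number $\mathcal E=\int_0^{1/k}p_\ell\,d\mu$ is at most $P_s(F)$, hence finite. By (4.4),
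$$\int_0^{1/k}T_\ell\,d\mu\ge(ck-C)\,\mathcal E-Ck^{1+s}V .$$
By (4.5) and $p_\ell\le V$, we have $\int_{1/k}^1T_\ell\,d\mu\ge-CkV$. By (4.3), $\int_0^1T_\ell\,d\mu\le CkV$. Together these give $\mathcal E\le Ck^sV$ for large $k$. Using $p_\ell\le V$ once more,
$$\int_0^1p_\ell\,d\mu\le Ck^sV=o(kV).$$

Now (4.5) yields $\int_0^\rho T_\ell\,d\mu\ge-kV(C\rho^{1-s}+o(1))$. Comparing with (4.3) proves (4.2). ∎

## 5. Monotonicity and density estimates

From now on, $\partial E$ denotes the closed set of points $x$ such that $0<|E\cap B_r(x)|<|B_r|$ for all $r>0$. If $|\partial E|=0$, then $E$ agrees almost everywhere with an open set whose topological boundary is $\partial E$.

Let $E$ be bounded with $P_s(E)<\infty$. For $Z=(x,z)\in\mathbb R^N\times(0,\infty)$, let $U(Z)$ be the convolution of $\chi_E$ with the probability density $c\,z^s(|x|^2+z^2)^{-(N+s)/2}$. By [CS], there is a constant multiple $d\mathfrak m$ of $z^{1-s}dZ$ such that
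$$P_s(E)=\int|\nabla U|^2\,d\mathfrak m,$$
and $U$ minimizes this energy among functions with trace $\chi_E$.

Fix a smooth $\phi$ with $\phi=1$ on $[0,\frac12]$, $\phi'<0$ on $(\frac12,1)$, and $\phi=0$ on $[1,\infty)$. Identifying $x$ with $(x,0)$, set
$$W(x,r)=r^{s-N}\int\phi\big(|Z-x|/r\big)\,|\nabla U|^2\,d\mathfrak m .$$
The Cauchy–Schwarz inequality on vertical segments gives
$$\int_{B_r(x)}|\chi_E-U(\cdot,z)|^2\le Cz^sr^{N-s}\,W(x,4r)\qquad(0<z\le r).\tag{5.1}$$
Combine this with the Poincaré inequality on $B_r(x)\times(r/2,r)$. For $\theta(x,r)=|E\cap B_r(x)|/|B_r|$ we obtain
$$\theta(x,r)\big(1-\theta(x,r)\big)\le C\,W(x,4r).\tag{5.2}$$

The next lemma is a version of results in [CRS, MSW].

**Lemma 5.** *Let $R>1$, and let the bounded set $E$ solve $H=f$ in $B_{R+2}$. There is $A\geq0$ such that, for $x\in B_R$ and $0<r\le1$, the function $\Theta(x,r)=W(x,r)+Ar^s$ satisfies*
$$r\,\partial_r\Theta(x,r)\ge2r^{s-N}\int\frac{|\phi'(|Z-x|/r)|}{r|Z-x|}\,\big((Z-x)\cdot\nabla U\big)^2\,d\mathfrak m .\tag{5.3}$$
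*In particular $0\le\Theta\le P_s(E)+A$. Moreover $|\partial E\cap B_{R-1}|=0$.*

*Proof.* Let $\Phi_t$ be the flow of $Y=\phi(|Z-x|/r)(Z-x)$, which preserves $\{z=0\}$. The energy of $U\circ\Phi_t^{-1}$ is at least $P_s(\Phi_t(E))$, with equality at $t=0$. So the two derivatives at $t=0$ agree:
$$\int\Big[\Big((N-s)\phi+\frac{|Z-x|}r\phi'\Big)|\nabla U|^2-\frac{2\phi'}{r|Z-x|}\big((Z-x)\cdot\nabla U\big)^2\Big]d\mathfrak m=\int_E\operatorname{div}\big(fY|_{z=0}\big)=O(r^N).$$
The terms containing $|\nabla U|^2$ add up to $-r^{N-s+1}\partial_rW$. This proves (5.3).

Let $x\in\partial E\cap B_{R-1}$ and $r\le1$. The ball $B_{r/4}(x)$ contains density points of both $E$ and $E^c$. By continuity, $\theta(y,\rho)=1/2$ for some $y\in B_{r/4}(x)$ and $\rho\le r/16$. By (5.2) and monotonicity,
$$c\le\Theta(y,4\rho)\le\Theta(y,r/4)\le CW(x,r)+Ar^s .$$
So for small $r$, uniformly in $x$, the half-ball of radius $r$ about $x$ carries energy at least $cr^{N-s}$. Hence $\partial E\cap B_{R-1}$ is covered by $Cr^{s-N}$ balls of radius $2r$, and it is a null set. ∎

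**For the rest of the paper, $E$ is as in Theorem 1 and solves $H=\lambda$.** By (2.2), Lemma 5 applies to $E\cap B_{R+2}$ for every $R>1$. Thus $|\partial E|=0$, and we take the open representative of $E$. Theorem 3, applied to $E$ and to $E^c$, gives at points of $\partial E$:
$$H_E\le\lambda\ \text{ if there is an exterior tangent ball},\qquad H_E\ge\lambda\ \text{ if there is an interior one.}\tag{5.4}$$

Density estimates for viscosity solutions are known in greater generality [KT]. Here a short argument suffices.

**Lemma 6.** *There is $c>0$ such that $|E\cap B_r(x)|\ge cr^N$ and $|B_r(x)\setminus E|\ge cr^N$ for all $x\in\partial E$ and $r\le1$.*

*Proof.* Let $y\in B_{r/3}(x)\setminus\overline E$. Let $p\in\partial E$ be a nearest point to $y$, and put $d=|y-p|<r/3$. The half-ball
$$\Sigma=\{z\in B_d(p):(z-p)\cdot(y-p)<0\}$$
is disjoint from $B_d(y)$. By (1.1) and (5.4), $\int_{\Sigma\setminus E}K(p-z)\,dz\le C_1d^{-s}$.

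Choose $\tau=\tau(N,s,\lambda)>0$ so small that $\int_{\Sigma\setminus B_{\tau d}(p)}K(p-z)\,dz\ge(C_1+1)d^{-s}$. Then $|E\cap\Sigma|\ge\tau^{N+s}d^N$. Since $\Sigma\subset B_{2d}(y)\subset B_r(x)$, the Hardy–Littlewood maximal function of $\chi_{E\cap B_r(x)}$ is at least $c$ at $y$.

The same bound is trivial on $E\cap B_{r/3}(x)$, so it holds almost everywhere in $B_{r/3}(x)$. The weak $(1,1)$ inequality gives the first estimate. The second follows in the same way from the other half of (5.4). ∎

Since $|E|<\infty$, Lemma 6 shows that $\partial E$ is bounded, and hence that $E$ is bounded. So Lemma 5 applies to $E$ itself, with $\overline E\subset B_R$. From now on $\Theta$ refers to $E$.

## 6. Proof of Theorem 1

By Proposition 4, Theorem 1 follows from the next statement.

**Proposition 7.** *We have $\mathcal H^{N-1}(\partial E)<\infty$, and $H_E^\varepsilon\to\lambda$ in $L^1(\partial E,\mathcal H^{N-1})$.*

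We use the following consequence of the Euclidean case of Moy's improvement of flatness theorem [Mo]. That theorem extends the one in [CRS] to sets whose nonlocal mean curvature is bounded in the viscosity sense. It gives uniform $C^{1,\alpha}$ estimates for $\alpha<s$; we need only the Lipschitz bound.

**Flatness theorem.** *There are $\sigma,r_*\in(0,1)$ and $L>0$, depending only on $N$ and $s$, with the following property. Let $F\subset\mathbb R^N$ be open, with $0\in\partial F$. Suppose that $H_F\le\sigma$ at points of $\partial F\cap B_1$ with an exterior tangent ball, and $H_F\ge-\sigma$ at those with an interior one. Suppose also that, for some unit vector $e$,*
$$B_1\cap\{x\cdot e<-\sigma\}\subset F\cap B_1\subset\{x\cdot e<\sigma\}.\tag{6.1}$$
*Then, in suitable orthonormal coordinates, $F$ agrees in $B_{r_*}$ with the subgraph of an $L$-Lipschitz function.*

For $x\in\partial E$, call $B_r(x)$ *flat* if $F=(E-x)/r$ satisfies (6.1) for some $e$. Put $M=4(1+L)/r_*$.

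### 6.1. Flat balls

**Lemma 8.** *Suppose that $B_{Mr}(x)$ is flat and $|\lambda|(Mr)^s\le\sigma$. Then $H_E^\varepsilon\to\lambda$ at $\mathcal H^{N-1}$-almost every point of $\partial E\cap B_r(x)$, and*
$$\mathcal H^{N-1}(\partial E\cap B_r(x))\le Cr^{N-1},\qquad\int_{\partial E\cap B_r(x)}\sup_{\varepsilon>0}|H_E^\varepsilon|\,d\mathcal H^{N-1}\le Cr^{N-1-s}.$$

Much stronger regularity is known for Lipschitz graphs [Fa], but a difference quotient estimate is enough here.

*Proof.* Rescale so that $B_r(x)=B_1$. Put $n=N-1$, and write $B'_\rho$ for balls in $\mathbb R^n$. By (5.4) and the flatness theorem, $E$ agrees in $B_{4(1+L)}$ with the subgraph $S$ of an $L$-Lipschitz function $\varphi:\mathbb R^n\to\mathbb R$ with $\varphi(0)=0$. This gives the area bound.

By (2.2), $S$ solves $H=f$ in that ball, with $\|f\|_{C^1(B_{3(1+L)})}\le C$. In $B_{3(1+L)}$, the differences $H^\varepsilon_E-H^\varepsilon_S$ are uniformly bounded and converge to $\lambda-f$. So it suffices to study $H_S^\varepsilon$.

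Let $\Psi_\varepsilon(h,t)=\int_0^tK^\varepsilon(h,\tau)\,d\tau$, and define $\Psi$ in the same way from $K$. These functions are even in $h$, odd in $t$, and bounded by $C|h|^{-n-s}$. Integrating vertically, for $x\in\mathbb R^n$ we have
$$H_S^\varepsilon(x,\varphi(x))=2\int_{\mathbb R^n}\Psi_\varepsilon\big(x-y,\varphi(x)-\varphi(y)\big)\,dy.\tag{6.2}$$
Apply (2.1) to fields equal to $\psi(x)e_N$ near the graph. This gives
$$\iint\Psi\big(x-y,\varphi(x)-\varphi(y)\big)\big(\psi(x)-\psi(y)\big)\,dx\,dy=\int f(x,\varphi(x))\,\psi(x)\,dx.\tag{6.3}$$
By approximation, (6.3) holds for all Lipschitz $\psi$ with compact support in $B_3'$.

For $0<|h|\le1/2$, let $w=(\varphi(\cdot+h)-\varphi)/|h|$, so that $|w|\le L$. Let $\psi$ be supported in $B'_2$, and subtract (6.3) for $\psi$ from (6.3) for $\psi(\cdot-h)$. We obtain
$$\iint a(x,y)\big(w(x)-w(y)\big)\big(\psi(x)-\psi(y)\big)\,dx\,dy\le C\|\psi\|_{L^1}.$$
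Here $a(x,y)$ is an average of $K(x-y,\tau)$ over values $|\tau|\le L|x-y|$. It is therefore comparable to $|x-y|^{-n-1-s}$.

Take $\psi=\zeta^2w$, with $\zeta\in C_c^\infty(B'_2)$ equal to $1$ on $B'_{3/2}$. Then
$$\big(w(x)-w(y)\big)\big(\psi(x)-\psi(y)\big)=\big((\zeta w)(x)-(\zeta w)(y)\big)^2-w(x)w(y)\big(\zeta(x)-\zeta(y)\big)^2 .$$
So $\zeta w$ is bounded in the Sobolev space $H^{(1+s)/2}(\mathbb R^n)$, uniformly in $h$. Hence $\|w-w(\cdot-h)\|_{L^2(B_1')}\le C|h|^{(1+s)/2}$. For $\Delta_h\varphi=\varphi(\cdot+h)+\varphi(\cdot-h)-2\varphi$, this says
$$\|\Delta_h\varphi\|_{L^2(B'_1)}\le C|h|^{(3+s)/2}.$$

In (6.2), pair $y=x+h$ with $y=x-h$. The resulting integrand is bounded, uniformly in $\varepsilon$, by
$$C\min\big\{|\Delta_h\varphi(x)|\,|h|^{-n-1-s},\ |h|^{-n-s}\big\}.$$
This function is integrable on $B_1'\times\mathbb R^n$, with integral at most $C$, because $(3+s)/2>1+s$. Thus $H_S^\varepsilon(x,\varphi(x))$ converges almost everywhere in $B_1'$ and is dominated by a function of $L^1$ norm at most $C$. By (6.3), the limit is $f(x,\varphi(x))$. ∎

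### 6.2. Balls that are not flat

We follow the quantitative stratification scheme of Cheeger and Naber [ChN]; see also [MSW].

**Lemma 9.** *For every $\gamma\in(0,1)$ there is $\delta\in(0,1)$ with the following property. If $x\in\partial E$, $r\le\delta$, and $B_{Mr}(x)$ is not flat, then the set*
$$\{y\in\partial E\cap B_r(x):\ \Theta(y,r/\delta)-\Theta(y,\delta r)<\delta\}$$
*lies within distance $\gamma r$ of an affine subspace of dimension $N-2$.*

*Proof.* Suppose the statement fails for $\delta_j\to0$, with points $x_j$ and radii $r_j\le\delta_j$. In the corresponding set we can choose $N$ points, each at distance at least $\gamma r_j$ from the affine hull of the previous ones. Let $E_j=(E-x_j)/r_j$. Along a subsequence, the rescaled points converge to affinely independent points $y^1,\dots,y^N$.

For fixed $z>0$, the extensions $U_j(\cdot,z)$ of $\chi_{E_j}$ are uniformly bounded and uniformly Lipschitz. By (5.1) and the bound on $\Theta$, the functions $\chi_{E_j}$ are therefore precompact in $L^2_{\rm loc}$. Pass to a limit $\chi_{E_\infty}$. The extensions converge to its extension $U_\infty$, locally in $C^1$ in $\{z>0\}$.

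Integrating (5.3) and passing to the limit gives $(Z-y^i)\cdot\nabla U_\infty=0$ for each $i$. So $E_\infty$ is invariant under dilations about each $y^i$. Compositions of these dilations give all translations parallel to the hyperplane through $y^1,\dots,y^N$. Hence $\chi_{E_\infty}$ is constant on each side of that hyperplane.

By Lemma 6, every limit of points of $\partial E_j$ lies in $\partial E_\infty$. In particular $0\in\partial E_\infty$, so $E_\infty=\{y\cdot e<0\}$ for some unit vector $e$. For large $j$, the two connected sets $B_M\cap\{\pm y\cdot e>\sigma M/2\}$ do not meet $\partial E_j$. By the convergence of $\chi_{E_j}$, the lower one lies in $E_j$ and the upper one in its complement. So $B_{Mr_j}(x_j)$ is flat, a contradiction. ∎

### 6.3. Proof of Proposition 7

Choose $C_0=C_0(N)\geq1$ with the following property, for all $\gamma\in(0,1)$. A $\gamma$-separated subset of $B_1$ has at most $C_0\gamma^{-N}$ points, and at most $C_0\gamma^{2-N}$ points if it lies within distance $\gamma$ of an affine subspace of dimension $N-2$.

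Since $s<1$, we can fix $\gamma$ with
$$C_0\gamma^{1-s}\le\tfrac12 .$$
Take $\delta$ from Lemma 9. Choose $r_0\le\delta$ with $|\lambda|(Mr_0)^s\le\sigma$, and put $r_j=\gamma^jr_0$. For $y\in\partial E$, let
$$J(y)=\{j\ge0:\ \Theta(y,r_j/\delta)-\Theta(y,\delta r_j)\ge\delta\}.$$
The intervals $(\delta r_j,r_j/\delta)$ have bounded overlap, and $\Theta(y,\cdot)$ is monotone and uniformly bounded. Hence $\#J(y)\le Q$ for an integer $Q$ independent of $y$. Define
$$S_m=\{y\in\partial E:\ B_{Mr_j}(y)\text{ is not flat for any }0\le j<m\},\qquad S_0=\partial E .$$

*Claim.* Every subset $T\subset S_m$ is covered by at most
$$n_m=C\,(m+1)^Q\,(C_0\gamma^{2-N})^m$$
balls of radius $r_m$ centered in $T$, with $C$ independent of $m$ and $T$.

To prove the claim, split $T$ into at most $(m+1)^Q$ classes according to the set $J=J(y)\cap[0,m)$. Fix a class $T'$. Since $\partial E$ is bounded, $T'$ is covered by a bounded number of balls of radius $r_0$ centered in $T'$.

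Given a ball $B_{r_j}(x)$ with $x\in T'$ and $j<m$, choose a maximal $r_{j+1}$-separated subset of $T'\cap B_{r_j}(x)$. The balls of radius $r_{j+1}$ about its points cover $T'\cap B_{r_j}(x)$. There are always at most $C_0\gamma^{-N}$ of them. If $j\notin J$, Lemma 9 shows that there are at most $C_0\gamma^{2-N}$. At most $Q$ indices belong to $J$, so iterating proves the claim.

By the choice of $\gamma$,
$$\sum_mn_m\,r_m^{N-1-s}\le C\sum_m(m+1)^Q\,2^{-m}<\infty.\tag{6.4}$$
In particular $\mathcal H^{N-1}(\bigcap_mS_m)=0$.

Now apply the claim to $T=S_m\setminus S_{m+1}$. For $x\in T$ the ball $B_{Mr_m}(x)$ is flat, so Lemma 8 applies to every ball of the cover. Summing over these balls and over $m$, and using (6.4), we get
$$\mathcal H^{N-1}(\partial E)+\int_{\partial E}\sup_{\varepsilon>0}|H_E^\varepsilon|\,d\mathcal H^{N-1}<\infty .$$
Lemma 8 also gives $H_E^\varepsilon\to\lambda$ almost everywhere on $\partial E$. Dominated convergence proves Proposition 7. ∎

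Propositions 4 and 7 give $|E\triangle B_E|=0$, which proves Theorem 1. ∎
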